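# The minimax swap regret with $N$ actions is of order $\sqrt{NT}$ for long horizons

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the swap regret of a player who chooses a probability distribution over $N$ actions in each of $T$ rounds. We prove a dynamic programming principle which identifies the minimax regret with the value of a control problem for martingales of stochastic matrices. From it we obtain the upper bound $17\sqrt{NT}$, which removes the factor $\sqrt{\log N}$ from the classical bound, and a matching lower bound for long horizons. We also give an explicit strategy, and we determine the minimax regret up to universal constants for all $T\ge N$.

**Keywords:** Swap regret, Minimax regret, Dynamic programming principle, Martingale, Stationary distribution.

**AMS subject classification:** 91A26, 68Q32, 90C39, 60G42

## 1. Introduction

Foster and Vohra [8] and Hart and Mas-Colell [9] studied procedures under which a player has no regret for not having replaced one action by another. If all players of a game use such procedures, the empirical play approaches the set of correlated equilibria. Swap regret allows all actions to be replaced at once. In round $t$ the player chooses a distribution $p_t$ on $[N]=\{1,\dots,N\}$ and then observes a loss vector $\ell_t\in[0,1]^N$. The swap regret is
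$$R_T=\max_{\phi:[N]\to[N]}\ \sum_{t=1}^T\sum_{i=1}^N p_{ti}\,(\ell_{ti}-\ell_{t\phi(i)}).\tag{1.1}$$
We write $V(N,T)$ for its minimax value. The methods of Stoltz and Lugosi [15] and of Blum and Mansour [2] give $V(N,T)=O(\sqrt{NT\log N})$.

Blum and Mansour also considered the variant in which regret is computed for actions sampled from $p_t$, and the opponent reacts to those actions. For that variant they proved a lower bound of order $\sqrt{NT}$. In 2020 Ito [10] raised it to $\sqrt{NT\log N}$ for a range of horizons. These lower bounds do not apply to (1.1).

Dagan, Daskalakis, Fishelson and Golowich [5] and, independently, Peng and Rubinstein [14] then showed that the two problems are very different for short horizons. They also proved lower bounds for (1.1). For long horizons these are of order $\sqrt{NT}/\log^5N$ in [5] and $\sqrt{N^{1-o(1)}T}$ in [14]. To our knowledge, the order of $V(N,T)$ for long horizons has remained open, and the upper bound $O(\sqrt{NT\log N})$ has not been improved there.

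In this paper we settle this question. We prove that
$$V(N,T)\le17\sqrt{NT}\qquad\text{for all }N\text{ and }T,$$
and that this order is attained whenever $T\ge N\theta_N^2$, where
$$\theta_N=\frac{\ln(8N)}{\ln\ln(8N)}.$$
Together with the algorithm of [5] and [14], our bounds give
$$V(N,T)\asymp\min\{\sqrt{NT},\ T/\theta_N\}\qquad\text{for all }T\ge N\ge2,$$
with universal constants. We do not optimize the constants, and we do not determine the order for $T<N$.

The logarithm in the classical bound is the entropy of one row of a stochastic matrix whose stationary distribution is played. A row with large stationary mass and large entropy sends its mass to states of small mass. By stationarity, as much mass must climb back. For a martingale of matrices, the expected amount of climbing can be computed from the terminal matrix alone, and after a suitable normalization it is $O(T)$. This is the main new point of the upper bound.

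Several ingredients are known. Playing a stationary distribution goes back to [8], [9], and running one learner for each row is the scheme of [2]. Our martingale representation is an instance of the duality in De Meyer [6] and Abernethy, Agarwal, Bartlett and Rakhlin [1]. For bounds on martingale variation by convex potentials see [12] and [11]. Regularizers with fractional powers of the logarithm appear in [13], and correction terms added to the losses appear in [4]. The lower bounds in [5] and [14] also traverse the leaves of a tree.

Section 2 states two inequalities for a modified entropy. Section 3 formulates the game and proves the dynamic programming principle. Section 4 proves the upper bound and gives an explicit strategy, and Section 5 proves the lower bound. The two inequalities are proved in the Appendix.

## 2. Preliminary results on entropy and stationary distributions

Let $N\ge2$. We denote by $\Delta$ the set of probability row vectors on $[N]$, and by $\mathcal K$ the set of $N\times N$ stochastic matrices. The $i$th row of $X\in\mathcal K$ is $X_i$. For matrices we put $\langle X,Z\rangle=\sum_{i,j}X_{ij}Z_{ij}$. A vector or matrix is called positive if all its entries are strictly positive.

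For $0<s\le1$ and $x\in\Delta$ define
$$\lambda(s)=1+\ln\frac1s,\qquad H(x)=\sum_jx_j\lambda(x_j)^{2/3},\qquad F(x)=H(x)^{-1/2},$$
where terms with $x_j=0$ are zero. Since $\lambda\ge1$, Jensen's inequality gives
$$1\le H(x)\le(1+\ln N)^{2/3},\qquad 0<F(x)\le1.\tag{2.1}$$
Thus the range of $F$ is bounded independently of $N$. In exchange, its convexity becomes weaker where $H$ is large.

**Proposition 2.1** *For positive $x\in\Delta$ and every $y\in\Delta$,*
$$F(y)-F(x)-\langle\nabla F(x),y-x\rangle\ge\frac{\|y-x\|_1^2}{24H(x)^2}.$$

The next estimate controls $H$ on the rows which carry stationary mass.

**Proposition 2.2** *Let $X\in\mathcal K$ be positive, let $p=pX$ be its stationary distribution, and let $M_1,\dots,M_N\ge1$. Put*
$$b_j=\frac{p_j}{M_j(1+\ln M_j)^2},\qquad v_{ij}=p_i\ln^2\Big(1+\frac{M_ib_j}{p_i}\Big).\tag{2.2}$$
*Then*
$$\sum_i\frac{p_i^2H(X_i)^2}{M_i}\le18+\langle X,v\rangle,\tag{2.3}$$
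$$0\le v_{ij}\le M_ib_j,\qquad v_{ij}^2\le10\,p_iM_i.\tag{2.4}$$

Both proofs are given in the Appendix.

## 3. Formulation of the game and its dynamic programming principle

A strategy is a sequence of maps $p_t=p_t(\ell_1,\dots,\ell_{t-1})\in\Delta$. We define
$$V(N,T)=\inf_{\text{strategies}}\ \sup_{\ell_1,\dots,\ell_T\in[0,1]^N}R_T.$$
The strategy is deterministic, so this definition covers an opponent who sees $p_t$ before choosing $\ell_t$.

Let $r(p,\ell)$ be the matrix with entries $p_i(\ell_i-\ell_j)$. For $Y\in\mathcal K$ we have
$$\langle Y,r(p,\ell)\rangle=\langle p-pY,\ell\rangle,\qquad \max_{\ell\in[0,1]^N}\langle p-pY,\ell\rangle=\tfrac12\|p-pY\|_1.\tag{3.1}$$
The second identity holds because the entries of $p-pY$ sum to zero. The extreme points of $\mathcal K$ correspond to the maps $\phi$, and hence
$$R_T=\max_{Y\in\mathcal K}\sum_{t=1}^T\langle p_t-p_tY,\ell_t\rangle.\tag{3.2}$$

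For $1\le t\le T+1$ and a matrix $z$, the value function of the game started in round $t$ is
$$u_t(z)=\inf_{\text{strategies}}\ \sup_{\ell_t,\dots,\ell_T}\ \max_{Y\in\mathcal K}\Big\langle Y,\ z+\sum_{s=t}^Tr(p_s,\ell_s)\Big\rangle.$$
In particular $V(N,T)=u_1(0)$.

We compare it with a control problem. An admissible control at $(t,X)$ is a $\mathcal K$-valued martingale $\mathbf X=(X_s,\mathcal F_s)_{t\le s\le T+1}$ on a finite probability space, with $\mathcal F_t$ trivial and $X_t=X$. Its payoff and the corresponding value function are
$$J_t(\mathbf X)=\frac12\,\mathbb E\sum_{s=t}^T\min_{p\in\Delta}\mathbb E\big[\|p-pX_{s+1}\|_1\,\big|\,\mathcal F_s\big],\qquad W_t(X)=\sup_{\mathbf X}J_t(\mathbf X).$$
Note that $0\le W_t\le T$ and $W_{T+1}=0$.

**Lemma 3.1** *For $t\le T$,*
$$u_t(z)=\inf_{p\in\Delta}\sup_{\ell\in[0,1]^N}u_{t+1}(z+r(p,\ell)),\tag{3.3}$$
$$W_t(X)=\sup_{\mathbb EY=X}\Big\{\frac12\min_{p\in\Delta}\mathbb E\|p-pY\|_1+\mathbb EW_{t+1}(Y)\Big\},\tag{3.4}$$
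*where $Y$ runs over random elements of $\mathcal K$ with finitely many values.*

**Proof:** A strategy from round $t$ consists of a first move $p$ and, for each $\ell$, a strategy from round $t+1$. Each continuation has worst-case payoff at least $u_{t+1}(z+r(p,\ell))$, and can be chosen within $\varepsilon$ of this number. This gives (3.3).

Conditioning an admissible control on the atoms of $\mathcal F_{t+1}$ gives "$\le$" in (3.4), with $Y=X_{t+1}$. Conversely, given $Y$, we attach an $\varepsilon$-optimal control to each of its finitely many values. The result is admissible, and this gives "$\ge$". $\square$

**Theorem 3.2** *For all $t$ and $z$,*
$$u_t(z)=\sup_{X\in\mathcal K}\{\langle X,z\rangle+W_t(X)\}.$$
*In particular, $V(N,T)=\sup_{\mathbf X}J_1(\mathbf X)$, where the initial matrix is arbitrary.*

**Proof:** For $t=T+1$ this is the definition. Suppose it holds for $t+1$. By (3.3) and (3.1),
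$$u_t(z)=\inf_p\sup_{Y\in\mathcal K}\big\{\langle Y,z\rangle+\tfrac12\|p-pY\|_1+W_{t+1}(Y)\big\}.$$
The supremum is unchanged if we take expectations under finitely supported laws of $Y$. The expectation is affine in the law, and it is convex and continuous in $p$ on the compact convex set $\Delta$. Under these conditions Fan's minimax theorem [7] permits us to exchange the infimum and the supremum. Thus
$$u_t(z)=\sup_Y\Big\{\langle\mathbb EY,z\rangle+\frac12\min_p\mathbb E\|p-pY\|_1+\mathbb EW_{t+1}(Y)\Big\},$$
and (3.4) completes the induction. $\square$

The next proposition shows that the value stays the same if the player chooses $p_t$ at random and the opponent fixes all losses in advance.

**Proposition 3.3** *For every admissible control $\mathbf X$ at time $1$ there is a random loss sequence, independent of the player's randomization, against which every randomized strategy has $\mathbb ER_T\ge J_1(\mathbf X)$.*

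**Proof:** On each atom of $\mathcal F_t$, consider the bilinear function
$$(p,\ell)\mapsto\mathbb E[\langle p-pX_{t+1},\ell\rangle\mid\mathcal F_t],$$
where $\ell$ is $\mathcal F_{t+1}$-measurable with values in $[0,1]^N$. By (3.1) and the minimax theorem, there is such an $\ell_t$ for which this function is at least $\frac12\min_{p'}\mathbb E[\|p'-p'X_{t+1}\|_1\mid\mathcal F_t]$ for all $p$.

Condition on the player's randomization. Then $p_t$ is $\mathcal F_t$-measurable. By (3.2) and the martingale property,
$$\mathbb ER_T\ge\mathbb E\sum_t\langle p_t-p_tX_{T+1},\ell_t\rangle=\mathbb E\sum_t\langle p_t-p_tX_{t+1},\ell_t\rangle\ge J_1(\mathbf X).\qquad\square$$

## 4. Upper bound and an explicit strategy

For $T<N$ we have $V(N,T)\le T\le\sqrt{NT}$. So we assume $T\ge N$ in this section. Given positive vectors $p_1,\dots,p_T\in\Delta$, put
$$M_{ti}=1+\frac NT\sum_{s<t}p_{si},\qquad 1\le t\le T+1.\tag{4.1}$$
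These weights increase with $t$, and $\sum_iM_{ti}\le2N$. Let $b_t$ and $v_t$ be defined by (2.2) from $p_t$ and $M_t$.

**Lemma 4.1** *For every $Y\in\mathcal K$, $\ \sum_{t=1}^T\langle Y,v_t\rangle\le4T$.*

**Proof:** The function $f(m)=m^{-1}(1+\ln m)^{-2}$ decreases on $[1,\infty)$, with $f(1)=1$ and $\int_1^\infty f=1$. Since $p_{tj}=\frac TN(M_{t+1,j}-M_{tj})\le1$,
$$\sum_tb_{tj}=\sum_tp_{tj}f(M_{tj})\le\sum_tp_{tj}f(M_{t+1,j})+\sum_t\big(f(M_{tj})-f(M_{t+1,j})\big)\le\frac TN+1\le\frac{2T}N.$$
By (2.4),
$$\sum_t\langle Y,v_t\rangle\le\sum_{i,j}M_{Ti}Y_{ij}\sum_tb_{tj}\le2N\cdot\frac{2T}N=4T.\qquad\square$$

**Theorem 4.2** *For all $N\ge2$ and $T\ge1$, $\ V(N,T)\le17\sqrt{NT}$.*

**Proof:** By Theorem 3.2 it suffices to bound $J_1(\mathbf X)$. Replacing each entry $X_{tij}$ by $(1-\varepsilon)X_{tij}+\varepsilon/N$ preserves the martingale property and changes $J_1$ by at most $\varepsilon T$. So we may assume that all $X_t$ are positive.

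Let $p_t$ be the stationary distribution of $X_t$. Then $p_t$, $M_t$ and $v_t$ are $\mathcal F_t$-measurable, and
$$p_t-p_tX_{t+1}=\sum_ip_{ti}(X_{ti}-X_{t+1,i}).$$
The triangle and Cauchy–Schwarz inequalities give $J_1(\mathbf X)\le\frac12\sqrt{S_1S_2}$, where
$$S_1=\mathbb E\sum_{t,i}\frac{p_{ti}^2H(X_{ti})^2}{M_{ti}},\qquad S_2=\mathbb E\sum_{t,i}\frac{M_{ti}\|X_{t+1,i}-X_{ti}\|_1^2}{H(X_{ti})^2}.$$

We first estimate $S_1$. The martingale property gives $\mathbb E\langle X_t,v_t\rangle=\mathbb E\langle X_{T+1},v_t\rangle$. We use (2.3), and then apply Lemma 4.1 on each path with $Y=X_{T+1}$:
$$S_1\le18T+\mathbb E\sum_t\langle X_{T+1},v_t\rangle\le22T.$$

For $S_2$ we apply Proposition 2.1. The gradient terms have mean zero, so
$$S_2\le24\,\mathbb E\sum_i\sum_{t=1}^TM_{ti}\big(F(X_{t+1,i})-F(X_{ti})\big).$$
By summation by parts, the inner sum equals
$$M_{Ti}F(X_{T+1,i})-F(X_{1i})-\sum_{t=2}^T(M_{ti}-M_{t-1,i})F(X_{ti}),$$
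which is at most $M_{Ti}$ by (2.1). Hence $S_2\le48N$, and
$$J_1(\mathbf X)\le\tfrac12\sqrt{1056\,NT}<17\sqrt{NT}.\qquad\square$$

The strategy behind Theorem 4.2 comes from the backward recursion (3.3). The same estimates also give a strategy which is computed forward in time.

Put $\eta=\frac16\sqrt{N/T}$. In round $t$ the player proceeds as follows.

(i) For each $i$, let $X_{ti}$ minimize over $x\in\Delta$ the convex function
$$\Psi_{ti}(x)=\sum_{s<t}\langle c_{si},x\rangle+\frac{M_{ti}}\eta F(x).$$

(ii) Play the stationary distribution $p_t$ of the matrix $X_t$ with these rows.

(iii) After observing $\ell_t$, put $c_{ti}=p_{ti}\ell_t+3\eta v_{ti}$, where $v_{ti}$ is the $i$th row of $v_t$.

Each round requires $N$ convex minimizations over the simplex and the solution of one linear system.

**Theorem 4.3** *For $T\ge N$ this strategy is well defined, and for every loss sequence*
$$R_T\le\Big(23+\frac{5N}{4T}(1+\ln N)^{4/3}\Big)\sqrt{NT}.$$
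*In particular, $R_T\le25\sqrt{NT}$ when $T\ge N(1+\ln N)^{4/3}$.*

**Proof:** Suppose that $x\in\Delta$ has a zero coordinate. Moving a small fraction $s$ of the way toward the uniform vector increases $H$ by an amount of order $s\ln^{2/3}(1/s)$, and changes the linear term by $O(s)$. So every minimizer of $\Psi_{ti}$ is positive. The first-order condition and Proposition 2.1 then give
$$\Psi_{ti}(x)\ge\Psi_{ti}(X_{ti})+\frac{M_{ti}\|x-X_{ti}\|_1^2}{24\eta H(X_{ti})^2},\qquad x\in\Delta.\tag{4.2}$$
Thus $X_t$ and $p_t$ are uniquely defined and positive.

Since $c_{ti}\ge0$, we have $\langle c_{ti},X_{ti}-x\rangle\le\frac12\|c_{ti}\|_\infty\|x-X_{ti}\|_1$. Also $\Psi_{t+1,i}(x)\ge\Psi_{ti}(x)+\langle c_{ti},x\rangle$. We combine these two facts with (4.2) and minimize the resulting quadratic in $\|x-X_{ti}\|_1$:
$$\min\Psi_{t+1,i}\ge\min\Psi_{ti}+\langle c_{ti},X_{ti}\rangle-\frac{3\eta}2\,\frac{\|c_{ti}\|_\infty^2H(X_{ti})^2}{M_{ti}}.$$

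Fix $Y\in\mathcal K$. We sum over $t$ and $i$, using $\min\Psi_{1i}\ge0$ and $\min\Psi_{T+1,i}\le\sum_t\langle c_{ti},Y_i\rangle+M_{T+1,i}/\eta$. This gives
$$\sum_{t,i}\langle c_{ti},X_{ti}-Y_i\rangle\le\frac{2N}\eta+\frac{3\eta}2\sum_{t,i}\frac{\|c_{ti}\|_\infty^2H(X_{ti})^2}{M_{ti}}.\tag{4.3}$$
Because $p_tX_t=p_t$, the left side equals
$$\sum_t\langle p_t-p_tY,\ell_t\rangle+3\eta\sum_t\langle X_t-Y,v_t\rangle.$$
By (2.4), $\|c_{ti}\|_\infty^2\le2p_{ti}^2+180\eta^2p_{ti}M_{ti}$. By (2.3) and (2.1), the right side of (4.3) is therefore at most
$$\frac{2N}\eta+54\eta T+3\eta\sum_t\langle X_t,v_t\rangle+270\eta^3T(1+\ln N)^{4/3}.$$
The terms $\langle X_t,v_t\rangle$ cancel. Lemma 4.1 and (3.2) now yield
$$R_T\le\frac{2N}\eta+66\eta T+270\eta^3T(1+\ln N)^{4/3}.$$
Substituting the value of $\eta$ gives the stated bound. $\square$

## 5. Lower bound and the order of the minimax regret

We construct a martingale of Markov kernels which forces the player onto one pair of actions after another.

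**Theorem 5.1** *There is a universal constant $c>0$ such that, for $T\ge N\ge2$,*
$$V(N,T)\ge c\min\{\sqrt{NT},\ T/\theta_N\}.$$

**Proof:** For an integer $n\ge1$, put $\kappa=\lceil\sqrt{2n}\,\rceil$ and $\delta=1/(2\kappa)$. By an $n$-walk we mean a symmetric random walk which starts at $1/2$, has steps $\pm\delta$, and is absorbed at $0$ and $1$. By Kolmogorov's inequality, it is absorbed within $n$ steps with probability at most $n/\kappa^2\le1/2$. We shall also use
$$\tfrac12\big(\|\xi+\zeta\|_1+\|\xi-\zeta\|_1\big)\ge\max\{\|\xi\|_1,\|\zeta\|_1\}.\tag{5.1}$$

Define the universal constant
$$K=2+\sum_{s\ge1}2^{-s}\big(1+(s+1)^{2\lceil\sqrt s\,\rceil}\big)<\infty.$$
If $N<2K$, let all rows of $X_t$ equal $(y_{t-1},1-y_{t-1},0,\dots,0)$, where $y$ is a $T$-walk. By (5.1), $J_1\ge T\delta/2$. This is of order $\sqrt T$, which suffices because $N$ is bounded. From now on $N\ge2K$.

*The tree.* Consider ordered trees of depth $d\ge1$, with all leaves at height $0$, in which every node of height $s$ has $r_s$ children. We require
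$$r_s=1+\lceil\sqrt s\,\rceil\quad(s<d),\qquad 2\le r_d\le1+\lceil\sqrt d\,\rceil.$$
The smallest such tree has two leaves, and consecutive possible numbers of leaves differ by a factor of at most $2$. So we can choose a tree with $L$ leaves, where $N/(2K)\le L\le N/K$. Since $\sqrt{(d-1)!}\le L\le N$, we have $d\le C\theta_N$ for a universal $C$.

Number the leaves $k=1,\dots,L$ from left to right, and put $m_s=(s+1)^2$. We use the following actions as states.

- Each leaf $k$ gives a pair $A_k=\{a_k,a_k'\}$. The leaf itself is identified with $a_k$.
- Each node $\nu$ of height $s\ge1$ gives the state $\nu$, and one state $(\nu,z)$ for each word $z\in[m_s]^{r_s-1}$.

There are at most $2^{-s}L$ nodes of height $s$, so we use at most $KL\le N$ actions. The remaining actions are called spare.

*The terminal matrix.* Put $n=\lfloor T/L\rfloor\ge2$ and $\varepsilon=1/(2d)$. For each node $\nu$ of height $s\ge1$, choose a uniform word $w_\nu\in[m_s]^{r_s-1}$. For each leaf $k$, choose an $n$-walk $(y^k_a)_{0\le a\le n-1}$. All these choices are independent. The random matrix $Y\in\mathcal K$ has the following transitions.

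- A spare action goes to the root.
- The state $\nu$ goes to $(\nu,w_\nu)$.
- The state $(\nu,z)$ goes to child number $1+j$ of $\nu$, where $j$ is the length of the longest common prefix of $z$ and $w_\nu$.
- Each state of $A_k$ goes to the root, to $a_k$ and to $a_k'$ with respective probabilities $\varepsilon$, $(1-\varepsilon)y^k_{n-1}$ and $(1-\varepsilon)(1-y^k_{n-1})$.

*The filtration.* Phase $k$ consists of the times $t=(k-1)n+1+a$ with $0\le a\le n-1$. At such a time, $\mathcal F_t$ is generated by:

- the walks of the leaves before $k$, and $y^k_0,\dots,y^k_a$;
- for each node $\nu$ of height $s\ge1$, the first $\min\{j_\nu,r_s-1\}$ letters of $w_\nu$, where $j_\nu$ is the number of children of $\nu$ all of whose leaves precede $k$.

For $t>Ln$ everything is revealed. This is a filtration, and $\mathcal F_1$ is trivial. Hence $X_t=\mathbb E[Y\mid\mathcal F_t]$ is an admissible control. We need the following lemma, whose proof is given afterwards.

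**Lemma 5.2** *If $t$ belongs to phase $k$, then for every $p\in\Delta$,*
$$p(A_k)+4d\,\|p-pX_t\|_1\ge2^{-10}.$$

Consider a time in phase $k$ with $a\le n-2$ at which $y^k$ is not absorbed. Only one step of $y^k$ is revealed next. So $X_{t+1}=X_t\pm Z$ with equal probabilities, where
$$\|pZ\|_1=2(1-\varepsilon)\delta\,p(A_k)\ge\delta\,p(A_k).$$
By (5.1) and Lemma 5.2, for every $p$,
$$\mathbb E\big[\|p-pX_{t+1}\|_1\mid\mathcal F_t\big]\ge\max\{\|p-pX_t\|_1,\ \delta\,p(A_k)\}\ge\frac{2^{-10}}{4d+2\kappa}.$$

The expected number of such times is at least $L(n-1)/2\ge T/6$. Moreover, $\kappa\le3\sqrt n\le3\sqrt{2KT/N}$. Therefore
$$J_1(\mathbf X)\ge\frac{2^{-10}\,T}{12(4d+2\kappa)}\ge\frac{c'T}{\theta_N+\sqrt{T/N}}$$
for a universal $c'>0$. Theorem 3.2 gives the result. $\square$

**Proof of Lemma 5.2:** We run the Markov chain with the fixed kernel $X=X_t$.

Let $\nu$ be an ancestor of leaf $k$, of height $s$. The leaf lies in the subtree of child number $j_\nu+1$. Row $\nu$ of $X$ is uniform on the states $(\nu,z)$ for which $z$ agrees with the $j_\nu$ revealed letters. Each of these states goes to child $j_\nu+1$ with probability $1-1/m_s$ if $j_\nu<r_s-1$, and with probability $1$ otherwise. So the chain goes from the root to $A_k$ in $2d$ steps with probability at least
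$$\prod_{s\ge1}\big(1-(s+1)^{-2}\big)=\tfrac12.$$

From any state, the chain reaches some leaf pair within $2d+1$ steps. It then returns to the root within $2d$ further steps with probability $1-(1-\varepsilon)^{2d}\ge1/2$. Thus it hits $A_k$ by time $6d+1\le8d$ with probability at least $1/4$. Once there, it stays until time $8d$ with probability at least $(1-\varepsilon)^{8d}\ge4^{-4}$. Hence $(pX^{8d})(A_k)\ge2^{-10}$.

Finally, $X$ is a contraction for $\|\cdot\|_1$, so
$$(pX^{8d})(A_k)-p(A_k)\le\tfrac12\|pX^{8d}-p\|_1\le4d\,\|pX-p\|_1.\qquad\square$$

We can now determine the order of the minimax regret.

**Theorem 5.3** *There are universal constants $c,C>0$ such that, for all $T\ge N\ge2$,*
$$c\min\{\sqrt{NT},\ T/\theta_N\}\le V(N,T)\le C\min\{\sqrt{NT},\ T/\theta_N\}.$$
*In particular, $V(N,T)$ is of order $\sqrt{NT}$ for $T\ge N\theta_N^2$. The lower bound also holds for the expected regret of randomized strategies against losses fixed in advance.*

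**Proof:** By Theorems 4.2 and 5.1 and Proposition 3.3, it remains to show that $V(N,T)\le CT/\theta_N$. For bounded $N$ this follows from $V\le T$.

For large $N$ we use [5, Theorem 1.1]; see also [14]. It concerns external regret, which is (1.1) restricted to constant maps $\phi$. It states that if some strategy has external regret at most $\varepsilon B$ in $B$ rounds, then for every integer $d\ge1$ some strategy has swap regret at most $(\varepsilon+1/d)B^d$ in $B^d$ rounds. Exponential weights gives $\varepsilon=\sqrt{\ln N/(2B)}$ by [3, Theorem 2.2].

Take $B=\lceil\ln^3N\rceil$ and $d=\lfloor\ln N/\ln B\rfloor$, so that $B^d\le N\le T$. Restart the strategy every $B^d$ rounds, and complete the last block with zero losses. Swap regret is subadditive over blocks, so
$$V(N,T)\le2T\Big(\frac1{\ln N}+\frac1d\Big)\le\frac{CT}{\theta_N}.\qquad\square$$

## Appendix

**Proof of Proposition 2.1**

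Let $h(s)=s\lambda(s)^{2/3}$. On $(0,1]$,
$$-h''(s)=\frac1s\Big(\frac23\lambda(s)^{-1/3}+\frac29\lambda(s)^{-4/3}\Big)\ge\frac2{3s\lambda(s)^{1/3}},$$
and $s\lambda(s)^{1/3}$ is increasing. We use Taylor's formula in the coordinates with $y_j<x_j$, and concavity in the others:
$$H(x)+\langle\nabla H(x),y-x\rangle-H(y)\ge\frac13\sum_j\frac{((x_j-y_j)^+)^2}{x_j\lambda(x_j)^{1/3}}.$$

We have $\sum_j(x_j-y_j)^+=\frac12\|x-y\|_1$ and $\sum_jx_j\lambda(x_j)^{1/3}\le H(x)^{1/2}$. By the Cauchy–Schwarz inequality,
$$H(y)-H(x)\le\langle\nabla H(x),y-x\rangle-\frac{\|y-x\|_1^2}{12H(x)^{1/2}}.\tag{A.1}$$
The convexity of $s\mapsto s^{-1/2}$ gives
$$F(y)-F(x)\ge-\tfrac12H(x)^{-3/2}\big(H(y)-H(x)\big).$$
Since $\nabla F=-\frac12H^{-3/2}\nabla H$, inserting (A.1) proves the proposition. $\square$

**Proof of Proposition 2.2**

Put $q_i=p_i/M_i$ and $g_i=\lambda(q_i)^{2/3}$. Then $\sum_iq_i\le1$ and $v_{ij}=p_i\ln^2(1+b_j/q_i)$. The concavity of the power $2/3$ gives
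$$\lambda(s)^{2/3}-\lambda(q)^{2/3}\le\frac23\lambda(q)^{-1/3}\ln\frac qs,\qquad 0<s,q\le1.\tag{A.2}$$

We first bound the entropy of a row. Apply (A.2) with $s=X_{ij}$ and $q=q_j$. Since $\lambda\ge1$ and $\frac23s\ln^+(q/s)\le\frac{2q}{3e}\le\frac q4$, we get $H(X_i)\le\frac14+\sum_jX_{ij}g_j$. Therefore
$$p_iH(X_i)\le\frac{p_i}4+p_ig_i+U_i,\qquad U_i:=p_i\sum_jX_{ij}(g_j-g_i)^+.\tag{A.3}$$

Next we use stationarity. It gives $\sum_{i,j}p_iX_{ij}(g_j-g_i)=0$, and hence
$$\sum_iU_i=\sum_{i,j}p_iX_{ij}(g_i-g_j)^+.\tag{A.4}$$
Let $\alpha_j=1+\ln M_j$. Then $1\le\alpha_j\le\lambda(q_j)$ and $q_j=\alpha_j^2b_j$. By (A.2) with $s=q_i$ and $q=q_j$,
$$(g_i-g_j)^+\le\frac43\alpha_j^{-1/3}\ln\alpha_j+\frac23\ln\Big(1+\frac{b_j}{q_i}\Big).$$
The first term on the right is at most $4/e<3/2$. The numbers $p_iX_{ij}$ sum to one, so (A.4) and the Cauchy–Schwarz inequality yield
$$\sum_iU_i\le\frac32+\frac23\langle X,v\rangle^{1/2}.\tag{A.5}$$

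Moreover,
$$\sum_i\frac{p_i^2g_i^2}{M_i}=\sum_ip_i\,q_i\lambda(q_i)^{4/3}\le\max_{a\ge1}e^{1-a}a^{4/3}=e^{-1/3}\Big(\frac43\Big)^{4/3}<\Big(\frac54\Big)^2.$$
Divide (A.3) by $\sqrt{M_i}\ge1$ and take Euclidean norms in $i$. Using (A.5), we obtain
$$\Big(\sum_i\frac{p_i^2H(X_i)^2}{M_i}\Big)^{1/2}\le\frac14+\frac54+\sum_iU_i\le3+\frac23\langle X,v\rangle^{1/2}.$$
Squaring, with $(a+b)^2\le2a^2+2b^2$, gives (2.3).

The first part of (2.4) follows from $\ln^2(1+s)\le s$ for $s\ge0$. For the second part, $b_j\le1$ and $q_i\le1$ give
$$\frac{v_{ij}^2}{p_iM_i}\le q_i\ln^4\frac2{q_i}\le2\max_{a\ge0}a^4e^{-a}=\frac{512}{e^4}<10.\qquad\square$$
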